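\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-existence and uniqueness of complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every conformal class on a non-compact manifold of dimension $n \geq 3$ contains a complete metric which is not the initial value of any complete Ricci flow. When $n \geq 4$ there are examples with positive Ricci curvature. No curvature bound is imposed on the flow. The proof rests on a sharp inequality for the scalar curvature, which also implies that a metric of bounded geometry has only one complete Ricci flow for as long as Shi's solution exists.
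\end{abstract}

\maketitle

\section{Introduction} \label{Intro}

Let $M$ be a connected $n$-dimensional manifold without boundary. By a {\em complete Ricci flow} we mean a family of metrics $g(t)$, smooth on $M \times [0,T]$ for some $T > 0$, such that every $g(t)$ is complete and
\begin{align} \label{RF}
\partial_t g = -2 \Ric_{g}.
\end{align}
Nothing is assumed about the growth of the curvature at infinity. The basic examples are due to Shi \cite{Shi}: a complete metric of bounded curvature is the initial value of a complete flow of bounded curvature. By Chen-Zhu \cite{CZ} (see also \cite{Kot}) this flow is unique among flows of bounded curvature, and we refer to its maximal extension in that class as {\em Shi's solution}.

It is natural to ask whether every complete metric is the initial value of a complete Ricci flow. On surfaces the answer is yes, and the flow is unique, by work of Giesen-Topping \cite{GT} and Topping \cite{TopU}. In higher dimensions there are existence theorems under various lower bounds on the curvature and volume; e.g., \cite{CRW}, \cite{BCRW}, \cite{ST}. In general the answer has long been expected to be no. A manifold with a sequence of thinner and thinner necks ought to pinch in zero time, and for $n \geq 4$ even positive Ricci curvature is not expected to help (see the surveys \cite{TopICM}, \cite{TopPIC}). We know of no proof of either assertion. The difficulty is that a hypothetical solution has unbounded curvature, so one must rule out an influence from infinity which keeps the necks open. The usual tool for this is Perelman's pseudolocality theorem \cite{Per}, but its extension to non-compact manifolds by Chau-Tam-Yu \cite{CTY} assumes that the curvature is bounded.

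Our main result confirms both expectations:

\begin{theorem} \label{Main}
$\mathrm{(i)}$ Let $M$ be non-compact of dimension $n \geq 3$. Every conformal class on $M$ contains a smooth complete metric with scalar curvature $R \geq -1$ which is not the initial value of a complete Ricci flow on any time interval.

$\mathrm{(ii)}$ For every $n \geq 4$, there is a smooth complete metric of positive Ricci curvature on $\mathbb{R}^2 \times S^{n-2}$ which is not the initial value of a complete Ricci flow on any time interval.
\end{theorem}

The strategy resembles that of the non-existence theorem of Gursky-Han \cite{GH} for Poincar\'e-Einstein metrics. They also had to exclude solutions for which no curvature estimates are available. Their idea was to use the one inequality that every solution inherits from its data, namely a lower bound for the scalar curvature (due in their setting to Qing \cite{Qing}). They then chose data of Gromov-Lawson type for which this inequality contradicts the topology. Here the initial metric plays the role of the conformal infinity. Our data contain necks of large positive scalar curvature, as in \cite{GL}, and the topological fact we contradict is that $M$ is connected.

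Our main inequality is Theorem \ref{Sharp} below. It is well known for compact flows, and the point is to prove it assuming only completeness. From it we deduce a pseudolocality theorem for complete flows, which has a second consequence:

\begin{theorem} \label{Unique}
Let $g_0$ be a complete metric with bounded curvature and positive injectivity radius. Then every complete Ricci flow with initial value $g_0$ agrees with Shi's solution on their common interval of existence. In particular, a complete Ricci flow starting from Euclidean $\mathbb{R}^n$ is static.
\end{theorem}

B.-L. Chen \cite{Chen} proved a result of this kind in dimension three for initial metrics of non-negative sectional curvature, and in particular for $\mathbb{R}^3$. His proof uses a pinching estimate special to that dimension. The results we know in higher dimensions assume a bound on the curvature of the flow, such as $|\Rm| \leq C/t$ in the work of M.-C. Lee \cite{Lee}.

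The paper is arranged as follows. Section \ref{SecHeat} collects the properties of the heat equation which hold along any complete flow. In Section \ref{SecEnt} we prove the sharp inequality, the pseudolocality theorem, and Theorem \ref{Unique}. The examples are constructed in Section \ref{SecObs}.

We write $\Box = \partial_t - \Delta_{g(t)}$, and $B_t(x,r)$ for a ball with respect to $g(t)$.

\section{The heat equation along a complete Ricci flow} \label{SecHeat}

The facts in this section are essentially known. The localization is that of Chen \cite{Chen}, conservation of mass was proved by Kuwada-Philipowski \cite{KP}, and the Poincar\'e inequality is due to Hein-Naber \cite{HN} in the case of bounded geometry. We include proofs to make it clear that no curvature bound is used.

Let $g(t)$ be a complete Ricci flow. Fix $o \in M$ and let $\rho(x,t) = d_{g(t)}(o,x)$. Given $t_0$ and $D > 0$, the ball $\overline{B}_{t_0}(o,2D)$ is compact, so on this ball $g(t) \to g(t_0)$ uniformly as $t \to t_0$. It therefore contains $\overline{B}_t(o,D)$ for $t$ near $t_0$. It follows that $\rho$ is locally Lipschitz and that the sets $\{ \rho \leq D \} \subset M \times [0,T]$ are compact. Choose $k_0 \geq 1$ such that
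\begin{align} \label{k0}
|\Rm| \leq k_0^2 \quad \mbox{on } \{ \rho \leq 1 \}.
\end{align}

We will use two estimates of Perelman (\cite{Per}, Lemma 8.3), both obtained from the second variation formula along one minimizing geodesic. First, near any point where $\rho > 1$ there is a smooth function $\widetilde{\rho} \geq \rho$ such that $\widetilde{\rho} = \rho$, $|\nabla \widetilde{\rho}| = 1$ and $\Box \widetilde{\rho} \geq -C(n) k_0$ at that point. We call $\widetilde{\rho}$ an upper barrier. Second, at times where the derivative exists,
\begin{align} \label{distort}
\partial_t \rho(x,t) \geq - C(n)/r \quad \mbox{if } |\Rm| \leq r^{-2} \mbox{ on } B_t(o,r) \cup B_t(x,r).
\end{align}

Fix a smooth convex function $\psi$ with $\psi = 3$ on $[0,2]$ and $\psi(r) = r$ for $r \geq 4$, and let $\Psi = \psi(\rho) \geq \rho$. At every point $\Psi$ has an upper barrier $\widetilde{\Psi}$ satisfying
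\begin{align} \label{barrier}
|\nabla \widetilde{\Psi}| \leq 1, \qquad \Box \widetilde{\Psi} > - C_0,
\end{align}
where $C_0 = C(n) k_0$.

\begin{proposition} \label{MP}
Let $w$ be smooth on $M \times [s,t_0] \subset M \times [0,T]$, with $w(\cdot,s)$ bounded below.

$\mathrm{(i)}$ If there are $c, A > 0$ such that $\Box w \geq c w^2$ wherever $w \leq -A$, then $w$ is bounded below.

$\mathrm{(ii)}$ If $w$ is bounded below and $\Box w \geq 0$, then $w \geq \inf w(\cdot,s)$.
\end{proposition}

\begin{proof}
For (i), increase $A$ so that $w(\cdot,s) \geq -A$. Let $\zeta$ be a smooth non-increasing function with $\zeta = 1$ on $[0,1]$ and $\zeta = 0$ on $[2,\infty)$, and let $\eta = \zeta(\Psi/L)^2$ for $L \geq 1$. Then $\eta w$ has compact support. Suppose its minimum is less than $-A$. It is attained at a time later than $s$, at a point where $w < -A$ and $\eta > 0$. This point remains a local minimum if we replace $\Psi$ by $\widetilde{\Psi}$. There $\nabla w = - w \nabla \eta/\eta$, so by (\ref{barrier})
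\begin{align*}
0 \geq \Box (\eta w) = \eta \Box w + w \Big( \Box \eta + 2 \frac{|\nabla \eta|^2}{\eta} \Big) \geq c \eta w^2 - \frac{C}{L} |w|,
\end{align*}
with $C$ independent of $L$. Thus $A < \eta |w| \leq C/(cL)$, which is false for large $L$. Letting $L \to \infty$ we get $w \geq -A$.

For (ii), the function $w + \epsilon ( \Psi + C_0 (t-s) )$ attains its minimum for each $\epsilon > 0$. By (\ref{barrier}) it can only do so at time $s$. Now let $\epsilon \to 0$.
\end{proof}

Since $\Box R = 2 |\Ric|^2 \geq \frac{2}{n} R^2$, we recover Chen's theorem that a lower bound for the initial scalar curvature is preserved.

For $s < t$, let $K(x,t;y,s) > 0$ be the minimal heat kernel; i.e., the increasing limit of the Dirichlet kernels of an exhaustion of $M$. In the variables $(y,s)$ it satisfies $(\partial_s + \Delta - R) K = 0$. We write
\begin{align} \label{nudef}
d\nu_{x,t;s} = K(x,t;\cdot,s)\, dV_{g(s)} = (4\pi \tau)^{-n/2} e^{-f} dV_{g(s)}, \qquad \tau = t - s,
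\end{align}
and drop the subscripts when they are clear. If $\varphi$ is smooth and bounded, then
\begin{align*}
P_{s,t} \varphi (x) = \int_M \varphi \, d\nu_{x,t;s}
\end{align*}
is a bounded solution of the heat equation, smooth on $M \times [s,T]$, with initial value $\varphi$. Proposition \ref{MP} gives $P_{s,t} 1 = 1$, so $\nu$ is a probability measure. We denote the variance with respect to $\nu$ by $\Var$.

\begin{proposition} \label{Heat}
Let $0 \leq s < t_0 \leq T$ and $\nu = \nu_{x,t_0;s}$.

$\mathrm{(1)}$ If $w$ is smooth and bounded below on $M \times [s,t_0]$ and $\Box w \geq 0$, then $\int w(\cdot,s) \, d\nu \leq w(x,t_0)$.

$\mathrm{(2)}$ If $\varphi$ is smooth and bounded, then $|\nabla P_{s,t_0} \varphi| \leq \sup |\nabla \varphi|$.

$\mathrm{(3)}$ If $\varphi$ is smooth and $|\nabla \varphi| \in L^2(\nu)$, then $\varphi \in L^2(\nu)$ and
\begin{align} \label{Poinc}
\Var(\varphi) \leq 2 (t_0 - s) \int |\nabla \varphi|^2 d\nu.
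\end{align}

$\mathrm{(4)}$ If $x = o$, then $\int \rho(\cdot,s) \, d\nu \leq 3 + C_0 (t_0 - s)$.
\end{proposition}

\begin{proof}
For (1), apply Proposition \ref{MP}(ii) to $w - P_{s,t}\varphi_j$, where the $\varphi_j$ are smooth, bounded, and increase to $w(\cdot,s)$. Similarly, if $\varphi \leq \Psi(\cdot,s)$ is smooth and bounded, then $\Psi + C_0(t-s) - P_{s,t}\varphi$ attains its minimum at time $s$. This gives (4).

For (2), we may assume $\nabla \varphi$ is bounded. Let $u = P_{s,t}\varphi$, so that $\Box |\nabla u|^2 = -2 |\nabla^2 u|^2$. If $A = 1 + 8 \sup u^2$ and $G = (A + u^2) |\nabla u|^2$, then
\begin{align*}
\Box G = -2 |\nabla u|^4 - 2 (A + u^2) |\nabla^2 u|^2 - 8 u \nabla^2 u (\nabla u, \nabla u) \leq - |\nabla u|^4 \leq - c G^2.
\end{align*}
By Proposition \ref{MP}(i), $G$ is bounded. We can then apply Proposition \ref{MP}(ii) to $-|\nabla u|^2$.

With $u$ as above, $w = u^2 - 2(t_0 - t) |\nabla u|^2$ is bounded and $\Box w = 4 (t_0 - t) |\nabla^2 u|^2$. Hence (1) gives (\ref{Poinc}) when $\varphi$ and $\nabla \varphi$ are bounded. In general we apply this case to $\eta_j \theta_k(\varphi)$. Here $\theta_k$ is smooth, bounded, $1$-Lipschitz and equal to the identity on $[-k,k]$, while $\eta_j \to 1$ are compactly supported cut-off functions with $\sup |\nabla \eta_j| \to 0$, which exist by completeness. Let $j \to \infty$ and then $k \to \infty$, using Fatou's lemma and the formula $\Var(\varphi) = \frac12 \iint (\varphi(y) - \varphi(z))^2 d\nu \, d\nu$.
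\end{proof}

\section{Complete Ricci flows and entropy} \label{SecEnt}

Throughout this section $g(t)$ is a complete Ricci flow with $R \geq -1$ at $t = 0$, and therefore at all times.

\begin{theorem} \label{Sharp}
Let $x \in M$ and $0 \leq s < t_0 \leq T$, and let $\nu = \nu_{x,t_0;s}$ and $f$ be given by (\ref{nudef}). Then
\begin{align} \label{KeyIn}
\int_M \big( |\nabla f|^2 + R \big) \, d\nu \leq \frac{n}{2(t_0 - s)}.
\end{align}
\end{theorem}

\begin{remark}
Equality holds on Euclidean space. For compact flows (\ref{KeyIn}) follows from Perelman's monotonicity formula (see \cite{Per}, \cite{Bam}), whose proof involves integrations by parts that we cannot justify here. We will instead dualize the term $|\nabla f|^2$, so that only the forward heat equation appears. For exact forms, identity (\ref{BoxH}) below is a version of Perelman's computation that has been used for flows of bounded curvature; see \cite{HJ}. The control of $\dv Y$ by $R$ is similar to an estimate of Bamler-Zhang \cite{BZ}.
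\end{remark}

\begin{proof}
Suppose $Y$ is a smooth bounded one-form on $M \times [s,t_0]$ which solves the Hodge heat equation
\begin{align} \label{Hodge}
\partial_t Y = \Delta Y - \Ric(Y),
\end{align}
and suppose $\dv Y$ is bounded at time $s$. The divergence commutes with the Hodge laplacian, and $g^{ij} \partial_t \Gamma_{ij}^k = 0$ by the contracted Bianchi identity. Therefore,
\begin{align} \label{three}
\Box R = 2 |\Ric|^2, \qquad \Box \dv Y = 2 \langle \Ric, \nabla Y \rangle, \qquad \Box |Y|^2 = -2 |\nabla Y|^2.
\end{align}

We first estimate $\dv Y$. For $\lambda \in \mathbb{R}$, let $E = R + \lambda \dv Y - \lambda^2 |Y|^2$. By (\ref{three}),
\begin{align*}
\Box E &= 2 |\Ric|^2 + 2 \lambda \langle \Ric, \nabla Y \rangle + 2 \lambda^2 |\nabla Y|^2 \\
&\geq |\Ric + \lambda \nabla Y|^2 \geq \frac{1}{n} \big( E + \lambda^2 |Y|^2 \big)^2.
\end{align*}
Since $Y$ is bounded, both parts of Proposition \ref{MP} apply in turn, and
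\begin{align} \label{divY}
R + \lambda \dv Y \geq \inf_{M \times \{s\}} \big( R + \lambda \dv Y - \lambda^2 |Y|^2 \big) > -\infty.
\end{align}
Given $\theta > 0$, we take $\lambda = \pm 2T/\theta$ and obtain
\begin{align} \label{absorb}
2T |\dv Y| \leq \theta R + C_{\theta}.
\end{align}

Now let $\tau = t_0 - t$, and define
\begin{align*}
H = \tau^2 R - 2 \tau \dv Y - |Y|^2 - \frac{n}{2} \tau.
\end{align*}
Using (\ref{three}) again,
\begin{align} \label{BoxH} \begin{split}
\Box H &= 2 |\tau \Ric - \nabla Y|^2 - 2 ( \tau R - \dv Y) + \frac{n}{2} \\
&= 2 \big| \tau \Ric - \nabla Y - \tfrac12 g \big|^2.
\end{split}
\end{align}
Hence $\Box (H + \theta R) \geq 0$, and by (\ref{absorb}) the function $H + \theta R$ is bounded below. Since $H \leq 0$ at time $t_0$, Proposition \ref{Heat}(1) gives $\int (H + \theta R) \, d\nu \leq \theta R(x,t_0)$. As $R \geq -1$, we may let $\theta \to 0$ to get
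\begin{align} \label{dual}
\int_M \big( \tau^2 R - 2 \tau \dv Y - |Y|^2 \big) \, d\nu \leq \frac{n}{2} \tau, \qquad \tau = t_0 - s.
\end{align}

Every compactly supported smooth one-form $Y_0$ is the value at time $s$ of such a solution. Indeed, solve (\ref{Hodge}) with zero boundary values on an exhaustion of $M$ by smooth compact domains. By (\ref{three}) these solutions are bounded by $\sup |Y_0|$, and by local parabolic estimates a subsequence converges smoothly on compact subsets of $M \times [s,t_0]$.

We take $Y_0 = - \tau \eta \, df$, where $0 \leq \eta \leq 1$ has compact support. Since $\int \dv Y_0 \, d\nu = \int \langle Y_0, df \rangle \, d\nu$, inequality (\ref{dual}) becomes
\begin{align*}
\int_M \big( R + (2\eta - \eta^2) |\nabla f|^2 \big) \, d\nu \leq \frac{n}{2\tau}.
\end{align*}
Letting $\eta$ increase to $1$ gives (\ref{KeyIn}).
\end{proof}

As in \cite{Bam}, combining (\ref{KeyIn}) with (\ref{Poinc}) shows that $f \in L^2(\nu)$ and
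\begin{align} \label{Varf}
\Var(f) \leq n + 2\tau.
\end{align}
In particular the {\em pointed Nash entropy}
\begin{align*}
\cN_{x,t}(\tau) = \int_M f \, d\nu_{x,t;t-\tau} - \frac{n}{2}
\end{align*}
is finite. It is invariant under parabolic rescaling.

\begin{corollary} \label{Mono}
$\cN_{x,t}(\tau)$ is non-increasing for $\tau \in (0,t]$.
\end{corollary}

\begin{proof}
Let $0 \leq s_0 < s_1 < t$, and write $K = K(x,t;\cdot,\cdot)$ and $\nu_s = \nu_{x,t;s}$. For $\epsilon > 0$, the function $b = K \log (1 + K/\epsilon)$ is positive and satisfies
\begin{align*}
(\partial_s + \Delta - R) b = \frac{2\epsilon + K}{(\epsilon + K)^2} |\nabla K|^2 + \frac{R K^2}{\epsilon + K} \leq G_{\epsilon} K,
\end{align*}
where $G_{\epsilon} = |\nabla f|^2 + RK/(\epsilon + K)$. Note that $|G_{\epsilon}| \leq |\nabla f|^2 + R + 2$, which is integrable with respect to $d\nu_s \, ds$ on $M \times [s_0,s_1]$ by (\ref{KeyIn}).

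Let $\Omega$ be a smooth compact domain. Let $\eta$ solve the heat equation on $\Omega \times [s_0,s_1]$ with zero boundary values and initial value $\chi$, where $0 \leq \chi \leq 1$ is smooth and supported in the interior of $\Omega$. The outward normal derivative of $\eta$ is non-positive, so
\begin{align*}
\frac{d}{ds} \int_{\Omega} \eta b \, dV \leq \int_{\Omega} \eta \, (\partial_s + \Delta - R) b \, dV \leq \int_{\Omega} \eta G_{\epsilon} \, d\nu_s.
\end{align*}
Integrate in $s$, let $\Omega$ exhaust $M$, and let $\chi$ increase to $1$. Then $\eta$ increases to $P_{s_0,s} 1 = 1$. After adding $\log \epsilon$ to both sides we have
\begin{align*}
\int \log (\epsilon + K) \, d\nu_{s_1} \leq \int \log (\epsilon + K) \, d\nu_{s_0} + \int_{s_0}^{s_1} \!\! \int G_{\epsilon} \, d\nu_s \, ds.
\end{align*}
Letting $\epsilon \to 0$, dominated convergence and (\ref{KeyIn}) give
\begin{align*}
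\int \log K \, d\nu_{s_1} \leq \int \log K \, d\nu_{s_0} + \frac{n}{2} \log \frac{t - s_0}{t - s_1}.
\end{align*}
This says that $\cN_{x,t}(t - s_1) \geq \cN_{x,t}(t - s_0)$.
\end{proof}

We say that an open set $U \subset M$ is a {\em $\delta$-Euclidean chart} centered at $p$ if it has coordinates $z : U \to \{ |z| < 4 \} \subset \mathbb{R}^n$, mapping onto this ball, in which $z(p) = 0$ and
\begin{align*}
|g_{ij} - \delta_{ij}| + |\partial_k g_{ij}| \leq \delta.
\end{align*}

\begin{theorem} \label{Pseudo}
There are constants $\delta \in (0,1)$ and $\Lambda$, depending only on $n$, with the following property. Let $g(t)$ be a complete Ricci flow with $R \geq -1$ at $t = 0$, and let $U$ be a $\delta$-Euclidean chart for $g(0)$ centered at $p$. Then for $0 < t \leq \min \{ \delta, T \}$,
\begin{align*}
|\Rm|(p,t) \leq \frac{\Lambda}{t}, \qquad \nu_{p,t;0}(U) \geq \frac34.
\end{align*}
\end{theorem}

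\begin{proof}
The argument follows the blow-up proofs in \cite{Per} and \cite{HN}, with a solution of the heat equation used to locate points relative to $U$. Fix a smooth function $0 \leq \varphi \leq 1$ on $\mathbb{R}^n$, supported in $\{ |z| \leq 2 \}$, with $\varphi(0) = 1$ and Euclidean gradient at most $2/3$. We view it as a function on $M$ and let $u = P_{0,t} \varphi$. For $\delta$ small we have $|\nabla \varphi| \leq 1$ and $|\Delta \varphi| \leq C(n)$. By Proposition \ref{Heat}(2), $Y = du$ is a bounded solution of (\ref{Hodge}). Therefore (\ref{divY}) gives $|\lambda| |\Delta u| \leq R + 1 + C(n) |\lambda| + \lambda^2$ for all $\lambda$. Choosing $\lambda^2 = R + 2$ at each point, we have
\begin{align} \label{uest}
|\nabla u| \leq 1, \qquad |\partial_t u| \leq C(n) \sqrt{R + 2}.
\end{align}

We claim that for suitable $\delta$ and $\Lambda$,
\begin{align} \label{claim}
|\Rm|(x,t) \leq \Lambda/t \quad \mbox{whenever } u(x,t) \geq 1/2 \mbox{ and } 0 < t \leq \delta.
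\end{align}
Assume this for the moment. As long as $u(p,t) \geq 1/2$, (\ref{uest}) gives $|\partial_t u(p,t)| \leq C t^{-1/2}$, and so $u(p,t) \geq 1 - 2C \sqrt{t}$. After decreasing $\delta$, it follows by continuity that $u(p,t) \geq 3/4$ for $t \leq \min\{\delta,T\}$. Since $\nu_{p,t;0}(U) \geq u(p,t)$, the theorem follows.

Suppose (\ref{claim}) fails. Then there is a sequence of flows and charts with $\delta_i \to 0$, and points $(x_i,t_i)$ with
\begin{align*}
t_i \leq \delta_i, \qquad u(x_i,t_i) \geq 1/2, \qquad t_i |\Rm|(x_i,t_i) \to \infty.
\end{align*}
We will usually omit the index. By $o(1)$ we mean a quantity bounded by a function of $n$ and $\delta_i$ which tends to zero.

\smallskip

\noindent {\em Step 1: a lower bound for the entropy.} We show that
\begin{align} \label{Nlow}
\cN_{x,t}(\tau) \geq - o(1) \quad \mbox{if } u(x,t) \geq 1/4 \mbox{ and } 0 < \tau \leq t \leq \delta_i.
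\end{align}
By Corollary \ref{Mono} it suffices to take $\tau = t$. Let $\nu = \nu_{x,t;0}$. The function $\varphi$ has mean at least $1/4$ and variance at most $2t$, so $\nu( \{ \varphi = 0 \} ) \leq 32 t$.

Fix a cut-off function $\chi$ which equals $1$ on $\{ |z| \leq 2 \}$ and is supported in $\{ |z| \leq 3 \}$. Define $q$ by $\chi^2 K \, dz = q \, d\nu$, with $q = 0$ outside $U$. Then $\| q - 1 \|_{L^2(\nu)} = o(1)$, and in particular $\mu = \int q \, d\nu = 1 + o(1)$. The Euclidean logarithmic Sobolev inequality for $w = \chi \sqrt{K}$ reads
\begin{align*}
\int \big( 4t |\partial w|^2 - w^2 \log w^2 \big) dz \geq \mu \Big( n + \frac{n}{2} \log (4\pi t) \Big) - \mu \log \mu.
\end{align*}
Substituting (\ref{nudef}), the terms containing $\log(4\pi t)$ cancel, and we get
\begin{align*}
\int q f \, d\nu \geq n \mu - \mu \log \mu + \int \chi^2 \log (\chi^2) K \, dz - t \int | \chi \partial f - 2 \partial \chi |^2 K \, dz.
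\end{align*}
The second and third terms on the right are $o(1)$. By (\ref{KeyIn}) we have $t \int |\nabla f|^2 d\nu \leq \frac{n}{2} + t$, so the last term is at least $-\frac{n}{2} - o(1)$. Thus $\int q f \, d\nu \geq \frac{n}{2} - o(1)$. On the other hand, if $\bar{f} = \int f \, d\nu$, then by (\ref{Varf})
\begin{align*}
\int q f \, d\nu = \mu \bar{f} + \int (q - 1)(f - \bar{f}) \, d\nu = \mu \bar{f} + o(1).
\end{align*}
Hence $\bar{f} \geq \frac{n}{2} - o(1)$, which is (\ref{Nlow}).

\smallskip

\noindent {\em Step 2: choosing a point.} Let $\rho$ and $k_0$ be as in Section \ref{SecHeat}, with $o = p$. Choose $L \geq \max \{ k_0, 2\rho(x_i,t_i) \}$, and on $M \times [0,t_i]$ define
\begin{align*}
\omega = \min \big\{ \sqrt{t}, \ u - \tfrac14, \ 1 - \rho/L \big\} \leq 1.
\end{align*}
The set $\{ \omega \geq 0 \}$ is compact, so $\omega |\Rm|^{1/2}$ attains its maximum $A$ at some point $(\bar{x},\bar{t})$. For large $i$ we have $\omega(x_i,t_i) = \sqrt{t_i}$, hence $A \to \infty$. Let $Q = |\Rm|^{1/2}(\bar{x},\bar{t})$ and $\bar{\omega} = \omega(\bar{x},\bar{t}) = A/Q$. We may assume $Q \geq A \geq 1$. By maximality,
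\begin{align} \label{16Q}
|\Rm| \leq 16 Q^2 \quad \mbox{on } \{ \omega \geq \bar{\omega}/4 \}.
\end{align}

On each time slice $\omega$ is $1$-Lipschitz. So if $\omega(y,t) \geq \bar{\omega}/2$, the bound (\ref{16Q}) holds on $B_t(y,1/(4Q))$. At such a point, (\ref{uest}) and (\ref{distort}) give
\begin{align*}
\partial_t \sqrt{t} \leq \frac{1}{\bar{\omega}} \leq Q, \qquad \partial_t u \leq C(n) Q, \qquad \partial_t \Big( 1 - \frac{\rho}{L} \Big) \leq C(n) \frac{Q + k_0}{L}.
\end{align*}
Since $L \geq k_0 \geq 1$, it follows that $\partial_t \omega(y,t) \leq C_1 Q$ for almost every such $t$, where $C_1 = C_1(n)$.

If $y \in B_{\bar{t}}(\bar{x},\bar{\omega}/4)$, then $\omega(y,\bar{t}) > 3 \bar{\omega}/4$. Going backwards in time, $\omega(y,\cdot)$ therefore stays above $\bar{\omega}/2$ on an interval of length $\bar{\omega}/(4 C_1 Q)$. In particular, this interval consists of positive times.

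We now rescale the flow parabolically by $Q^2$ and translate $\bar{t}$ to $0$. The new flows are complete and satisfy $R \geq -1$, $|\Rm|(\bar{x},0) = 1$, and
\begin{align} \label{parab}
|\Rm| \leq 16 \quad \mbox{on } B_0(\bar{x},A/4) \times [-A/(4C_1),0].
\end{align}
By (\ref{Nlow}), $\cN_{y,0}(1) \geq -o(1)$ for every $y \in B_0(\bar{x},A/4)$.

\smallskip

\noindent {\em Step 3: passing to the limit.} Let $y \in B_0(\bar{x},A/8)$ and $\nu = \nu_{y,0;-1}$, with $i$ large. By (\ref{parab}) and Proposition \ref{Heat}(4) with $o = y$, there is a $D = D(n)$ such that $\nu(B_{-1}(y,D)) \geq 3/4$. The entropy bound and (\ref{Varf}) show that $f \geq -C(n)$, and so $K \leq C(n)$, on a set of $\nu$-measure at least $3/4$. Intersecting the two sets, we find that $B_{-1}(y,D)$ has volume at least $c(n) > 0$. By \cite{CGT}, the injectivity radius at $(y,-1)$ has a uniform lower bound.

Hamilton's compactness theorem \cite{Ham} now gives a subsequence converging smoothly to a pointed flow $(M_{\infty}, g_{\infty}(t), x_{\infty})$, $t \leq 0$. Its time slices are complete and of bounded geometry, with $|\Rm| \leq 16$ and $|\Rm|(x_{\infty},0) = 1$.

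The kernels $K_i = K(\bar{x},0;\cdot,\cdot)$ have mass one. By local parabolic estimates, a subsequence converges smoothly on compact subsets of $M_{\infty} \times [-1,0)$ to a function with mass at most one at each time. This function dominates the Dirichlet kernel of every compact domain, and hence the kernel $K_{\infty}$ based at $(x_{\infty},0)$. Since $K_{\infty}$ has mass one, the two agree.

Consider the time $-1$. On a fixed ball, whose $\nu_i$-measure is bounded below, the functions $f_i$ are uniformly bounded. Together with (\ref{Varf}) this implies $\int f_i^2 \, d\nu_i \leq C$. The integral of $|f_i|$ over the complement of a large ball is therefore uniformly small, and
\begin{align*}
\cN_{x_{\infty},0}(1) = \lim_{i \to \infty} \cN_{\bar{x},0}(1) \geq 0.
\end{align*}
For flows of bounded geometry, Perelman's entropy formula gives (see \cite{HN})
\begin{align*}
\cN_{x_{\infty},0}(1) = - \int_0^1 2\tau (1 - \tau) \int \Big| \Ric + \nabla^2 f - \frac{g_{\infty}}{2\tau} \Big|^2 d\nu_{x_{\infty},0;-\tau} \, d\tau.
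\end{align*}
Hence $\Ric + \nabla^2 f = g_{\infty}/(2\tau)$ for $0 < \tau < 1$. In particular $\nabla f$ grows at most linearly, and the diffeomorphisms it generates show that the metrics $\tau^{-1} g_{\infty}(-\tau)$ are all isometric. Thus $\tau \sup |\Rm|(\cdot,-\tau)$ is constant. As it is at most $16 \tau$, it vanishes. This contradicts $|\Rm|(x_{\infty},0) = 1$, and (\ref{claim}) is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Unique}]
Let $g(t)$ be a complete flow with $g(0) = g_0$. After multiplying $g_0$ by a large constant, we have $R \geq -1$ and $|\Rm| \leq 1$, and harmonic coordinates \cite{JK} provide a $\delta$-Euclidean chart centered at every point. By Theorem \ref{Pseudo}, $|\Rm| \leq \Lambda/t$ on all of $M$ for a short time.

We now use Theorem 3.1 of \cite{Chen}: if the balls $B_t(x,1)$ are relatively compact, $|\Rm| \leq 1$ on $B_0(x,1)$ at $t = 0$, and $|\Rm| \leq \Lambda/t$ on $B_t(x,1)$, then $|\Rm|(x,t) \leq C(n,\Lambda)$. It follows that $g(t)$ has bounded curvature for a short time, and by \cite{CZ} it agrees there with Shi's solution.

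Every time slice of Shi's solution has bounded curvature and is uniformly equivalent to $g_0$, so by \cite{CGT} it has positive injectivity radius. The argument can therefore be repeated at any time up to which the two flows agree. Since agreement is a closed condition, the theorem follows.
\end{proof}

\section{Obstructions to complete Ricci flows} \label{SecObs}

We now turn to Theorem \ref{Main}. Consider a long neck of very large scalar curvature which separates two regions of unit size. By (\ref{KeyIn}), after a short time the measures $\nu_{x,t;0}$ give little mass to the neck. By (\ref{Poinc}), none of them can be divided evenly between its two sides. However, Theorem \ref{Pseudo} shows that each side carries most of the mass for some $x$, and on a connected manifold this is impossible. The next result makes this precise. From now on $\delta = \delta(n)$ is the constant of Theorem \ref{Pseudo}.

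\begin{theorem} \label{Neck}
Let $(M,g)$ be complete with $R \geq -1$, and let $A \geq 2(n+2)/\delta$. Suppose there is a smooth function $\varphi : M \to [0,1]$ such that

\smallskip

$\mathrm{(1)}$ $\varphi = 0$ on some $\delta$-Euclidean chart, and $\varphi = 1$ on another;

$\mathrm{(2)}$ $16(n+2) |\nabla \varphi|^2 \leq R + 1$;

$\mathrm{(3)}$ $R + 1 \geq A$ on $\{ 0 < \varphi < 1 \}$.

\smallskip

\noindent Then any complete Ricci flow on $[0,T]$ with initial value $g$ has $T < 2(n+2)/A$.
\end{theorem}

\begin{proof}
Suppose the flow exists up to the time $t = 2(n+2)/A \leq \delta$, and let $h = P_{0,t} \varphi$. Fix $x \in M$ and let $\nu = \nu_{x,t;0}$. By Theorem \ref{Sharp},
\begin{align*}
\int (R + 1) \, d\nu \leq \frac{n}{2t} + 1 \leq \frac{n+2}{2t} = \frac{A}{4}.
\end{align*}
Since $R + 1 \geq 0$, condition (3) implies $\nu( \{ 0 < \varphi < 1 \} ) \leq 1/4$. Condition (2) and (\ref{Poinc}) imply $\Var(\varphi) \leq 1/16$. Consequently,
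\begin{align*}
h(x) \big( 1 - h(x) \big) = \int \varphi (1 - \varphi) \, d\nu + \Var(\varphi) \leq \frac18,
\end{align*}
so $h$ never takes the value $1/2$. By Theorem \ref{Pseudo}, $h \leq 1/4$ at the center of the first chart and $h \geq 3/4$ at the center of the second. Since $h$ is continuous and $M$ is connected, this is a contradiction.
\end{proof}

It remains to construct complete metrics which satisfy these hypotheses for arbitrarily large $A$.

\begin{proof}[Proof of Theorem \ref{Main}$\mathrm{(i)}$]
By M\"uller-Nardmann \cite{MN}, every conformal class contains a complete metric $g_0$ of bounded geometry. After multiplying $g_0$ by a large constant, we may assume that $R_{g_0} \geq -1/2$ and that there is a relatively compact $\delta$-Euclidean chart $U_0$. Let $\alpha = \frac34 (n-2)$.

Choose a locally finite sequence of disjoint balls $B_j = B(p_j, 2r_j)$ which do not meet $U_0$. In $B_j$, let $r$ denote the distance to $p_j$. Since $\Delta_{g_0} r = (n-1)/r + O(r)$, we can take $r_j$ so small that $r$ is smooth on $B_j \setminus \{ p_j \}$ and
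\begin{align} \label{super}
- \Delta_{g_0} r^{-\alpha} \geq c_0 r^{-\alpha - 2}, \qquad c_0 = \tfrac12 \alpha (n - 2 - \alpha) > 0.
\end{align}
Let $0 \leq \chi_j \leq 1$ be a cut-off function with compact support in $B_j$, equal to $1$ for $r \leq r_j$. Fix a smooth, concave, non-decreasing function $\Theta$ with $\Theta(y) = y$ for $y \leq 1$ and $\Theta(y) = 2$ for $y \geq 3$.

We will choose a constant $D = D(n)$, then $\sigma = \sigma_j < r_j$, and finally $\ell = \ell_j < e^{-D} \sigma$. Define
\begin{align*}
w = 1 + \chi_j \, (\sigma/\ell)^{\alpha} \, \Theta \big( (\ell/r)^{\alpha} \big) \quad \mbox{in } B_j,
\end{align*}
and $w = 1$ outside these balls. Then $w$ is constant near each $p_j$, and hence smooth. Since $w \geq 1$, the metric $g = w^{4/(n-2)} g_0$ is complete. Its scalar curvature satisfies
\begin{align} \label{Rconf}
R \geq - \frac{4(n-1)}{n-2} \, w^{-\frac{n+2}{n-2}} \Delta_{g_0} w - \frac12.
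\end{align}
For $r \leq r_j$ we have $\Delta_{g_0} w \leq 0$, by (\ref{super}) and the properties of $\Theta$. For $r \geq r_j$ we have $w = 1 + \sigma^{\alpha} \chi_j r^{-\alpha}$, so $|\Delta_{g_0} w| \leq C_j \sigma^{\alpha}$. If each $\sigma_j$ is small enough, then $R \geq -1$ on $M$.

Next, consider the neck $N_j = \{ e^{-D} \sigma \leq r \leq \sigma \}$. There $w = 1 + (\sigma/r)^{\alpha} \leq 2 (\sigma/r)^{\alpha}$, so (\ref{super}) and (\ref{Rconf}) give
\begin{align} \label{Rneck}
R + 1 \geq c_1 w^{-\frac{4}{n-2}} r^{-2} = c_1 |\nabla \log r|_g^2,
\end{align}
with $c_1 = c_1(n) > 0$. Let $\vartheta$ be a smooth function with $\vartheta = 0$ on $(-\infty,0]$, $\vartheta = 1$ on $[1,\infty)$, and $0 \leq \vartheta' \leq 2$. Define
\begin{align*}
\varphi_j = \vartheta \big( D^{-1} \log (\sigma/r) \big) \quad \mbox{in } B_j,
\end{align*}
with $\varphi_j(p_j) = 1$ and $\varphi_j = 0$ outside $B_j$. If we take $D^2 = 64(n+2)/c_1$, then $\varphi_j$ satisfies condition (2) of Theorem \ref{Neck}. Since $w \leq 2 e^{\alpha D}$ on $N_j$, (\ref{Rneck}) also gives $R + 1 \geq c(n) \sigma^{-2}$ there. By decreasing $\sigma_j$ we obtain condition (3) with $A = j$. None of these estimates depends on $\ell$.

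Finally, on the ball $\{ r \leq 3^{-1/\alpha} \ell \}$ we have $\varphi_j = 1$ and $g = \beta^2 g_0$, where
\begin{align*}
\beta = \big( 1 + 2 (\sigma/\ell)^{\alpha} \big)^{2/(n-2)} \geq (\sigma/\ell)^{3/2}.
\end{align*}
As $\ell \to 0$, both $\beta$ and $\beta \ell$ tend to infinity. For small $\ell_j$, rescaled normal coordinates at $p_j$ therefore give a $\delta$-Euclidean chart inside this ball. Since $g = g_0$ and $\varphi_j = 0$ on $U_0$, condition (1) holds as well.

By Theorem \ref{Neck}, a complete Ricci flow on $[0,T]$ with initial value $g$ would satisfy $T < 2(n+2)/j$ for all large $j$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}$\mathrm{(ii)}$]
We use a doubly warped product of the kind introduced by Nabonnand \cite{Nab}. Let $m = n - 2 \geq 2$ and $\epsilon = 1/(100m)$. Choose a smooth function $\gamma : \mathbb{R} \to [0,\infty)$ which vanishes on $(-\infty,0]$ and satisfies $|\gamma'|, |\gamma''| \leq \epsilon$. We also require that
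\begin{align*}
\gamma = j \ \mbox{ on } I_j, \qquad \gamma = 0 \ \mbox{ on } J_j,
\end{align*}
for a sequence of unit intervals $I_1 < J_1 < I_2 < J_2 < \cdots$ in $(0,\infty)$. This is possible if the intervals are far enough apart. Using polar coordinates on $\mathbb{R}^2$, define
\begin{align*}
g = dr^2 + a(r)^2 d\theta^2 + b(r)^2 g_{S^m}, \qquad a = r (1 + r^2)^{-1/4}, \quad b = e^{-\gamma(\log r)}.
\end{align*}
This is a smooth complete metric on $\mathbb{R}^2 \times S^m$. The eigenvalues of its Ricci tensor are
\begin{align} \label{eig}
- \frac{a''}{a} - m \frac{b''}{b}, \qquad - \frac{a''}{a} - m \frac{a' b'}{ab}, \qquad (m-1) \frac{1 - (b')^2}{b^2} - \frac{b''}{b} - \frac{a' b'}{ab},
\end{align}
the last with multiplicity $m$. We compute
\begin{align*}
- \frac{a''}{a} = \frac{6 + r^2}{4 (1 + r^2)^2}, \qquad 0 < \frac{a'}{a} \leq \frac1r.
\end{align*}
For $r \leq 1$ we have $b = 1$, and all the eigenvalues are positive. For $r \geq 1$,
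\begin{align*}
- \frac{a''}{a} \geq \frac{1}{8r^2}, \qquad \Big| \frac{b'}{b} \Big| \leq \frac{\epsilon}{r}, \qquad \Big| \frac{b''}{b} \Big| \leq \frac{3\epsilon}{r^2}.
\end{align*}
Hence the first two eigenvalues in (\ref{eig}) are positive. Since $b \leq 1$, the third is at least $\frac12 b^{-2}$. Thus $\Ric > 0$ and $R \geq b^{-2}$ everywhere.

Let $p_j$ be a point at which $\log r$ is the midpoint of $J_j$. The metric $g$, based at $p_j$, converges smoothly to the product of the flat plane and the unit sphere. So there is a constant $\beta$ such that $\beta^2 g$ has a $\delta$-Euclidean chart in $\{ r < 1 \}$, and another in $\{ \log r \in J_j \}$ for every large $j$.

Let $\varphi_j$ be a function of $r$ which increases from $0$ to $1$ within $\{ \log r \in I_j \}$, is constant on either side, and satisfies $|\varphi_j'| \leq 1$. On $\{ \log r \in I_j \}$, with respect to $\beta^2 g$,
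\begin{align*}
|\nabla \varphi_j|^2 \leq \beta^{-2}, \qquad R \geq \beta^{-2} e^{2j}.
\end{align*}
For large $j$, Theorem \ref{Neck} applies with $A = \beta^{-2} e^{2j}$. Letting $j \to \infty$, we conclude that no complete Ricci flow has initial value $\beta^2 g$.
\end{proof}

\begin{remark}
After a fixed rescaling, Theorem \ref{Neck} also applies to the traditional candidate: a chain of unit spheres joined by necks of positive scalar curvature, which contain round cylinders whose radii tend to zero and whose ratios of length to radius tend to infinity. Our arguments do not exclude incomplete solutions of (\ref{RF}). They also do not decide whether every complete three-manifold of non-negative Ricci curvature admits a complete flow.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bam} R. H. Bamler, {\em Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{BCRW} R. H. Bamler, E. Cabezas-Rivas, B. Wilking, {\em The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

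\bibitem{BZ} R. H. Bamler, Q. S. Zhang, {\em Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017).

\bibitem{CRW} E. Cabezas-Rivas, B. Wilking, {\em How to produce a Ricci flow via Cheeger-Gromoll exhaustion}, J. Eur. Math. Soc. 17 (2015).

\bibitem{CTY} A. Chau, L.-F. Tam, C. Yu, {\em Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, {\em Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem{Chen} B.-L. Chen, {\em Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CZ} B.-L. Chen, X.-P. Zhu, {\em Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem{GT} G. Giesen, P. M. Topping, {\em Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations 36 (2011).

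\bibitem{GL} M. Gromov, H. B. Lawson, {\em The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem{GH} M. J. Gursky, Q. Han, {\em Poincar\'e-Einstein metrics and Yamabe invariants}, arXiv preprint (2017); published as {\em Non-existence of Poincar\'e-Einstein manifolds with prescribed conformal infinity}, Geom. Funct. Anal. 27 (2017).

\bibitem{HJ} M. Hallgren, W. Jian, {\em Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. (2023).

\bibitem{Ham} R. S. Hamilton, {\em A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995).

\bibitem{HN} H.-J. Hein, A. Naber, {\em New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{JK} J. Jost, H. Karcher, {\em Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. 40 (1982).

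\bibitem{Kot} B. Kotschwar, {\em An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014).

\bibitem{KP} K. Kuwada, R. Philipowski, {\em Non-explosion of diffusion processes on manifolds with time-dependent metric}, Math. Z. 268 (2011).

\bibitem{Lee} M.-C. Lee, {\em Uniqueness of Ricci flow with scaling invariant estimates}, arXiv preprint (2025).

\bibitem{MN} O. M\"uller, M. Nardmann, {\em Every conformal class contains a metric of bounded geometry}, Math. Ann. 363 (2015).

\bibitem{Nab} P. Nabonnand, {\em Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris 291 (1980).

\bibitem{Per} G. Perelman, {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Qing} J. Qing, {\em On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003), no. 21.

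\bibitem{Shi} W.-X. Shi, {\em Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\bibitem{ST} M. Simon, P. M. Topping, {\em Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. 25 (2021).

\bibitem{TopICM} P. M. Topping, {\em Ricci flows with unbounded curvature}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem{TopU} P. M. Topping, {\em Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).

\bibitem{TopPIC} P. M. Topping, {\em Ricci flow and PIC1}, arXiv preprint (2023).

\end{thebibliography}

\end{document}
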